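\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\OC}{\mathcal O\mathbb C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bR}{\mathbf R}
\newcommand{\dR}{\mathrm{dR}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
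\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MC}{\operatorname{MC}}

\begin{document}

\title[Accessory parameters of Picard--Fuchs equations]{A finiteness theorem for the accessory parameters of Picard--Fuchs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14D07, 14G22, 14F30, 34M35}
\keywords{Picard--Fuchs differential operator; accessory parameter; geometric origin; middle convolution; $p$-adic Simpson correspondence}

\begin{abstract}
We prove that, once the singular points and the local exponents are prescribed, only finitely many irreducible Fuchsian operators over number fields of bounded degree come from geometry. The order is arbitrary, and nothing is assumed about the underlying varieties or about the field generated by the traces of the monodromy. The same holds for connections on any smooth variety over a finitely generated field of characteristic zero. This is a de Rham counterpart of the finiteness theorems of Deligne and Litt. The main step is a uniform comparison of lattices in $p$-adic Hodge theory, valid however bad the reduction of the connection is.
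\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Legendre's equation
\[
\big((1-x^2)y'\big)'+\nu(\nu+1)y=0
\]
is determined by its singularities and local exponents, and it comes from geometry exactly when $\nu$ is rational. With one more singular point there is no such simple rule. The equations
\begin{equation}
\big(x(1-11x-x^2)y'\big)'=(x+\lambda)y
\label{apery}
\end{equation}
have the same exponents for all values of the \emph{accessory parameter} $\lambda$. For $\lambda=3$ one solution is Ap\'ery's series
\[
\sum_{n=0}^\infty x^n\sum_{k=0}^n\binom nk^2\binom{n+k}k,
\]
a period of a family of elliptic curves. A general value of $\lambda$ has no such meaning. Which accessory parameters are arithmetically special is a question that goes back to Dwork; see \cite{Be02,Za09}.

Dwork \cite{Dw90} expected the special equations of order two to reduce to the hypergeometric one, but they do not \cite{Kr96,BM10,FLQ25}. Van Hoeij, van Straten and Zudilin \cite{HSZ23} came across a whole family of second order equations solved by integrals on genus~2 curves with real multiplication, and went on to produce examples of arbitrarily high genus. So the order of an equation does not limit the size of the geometry behind it, nor the field generated by the traces of its monodromy. The known finiteness theorems \cite{De87,Li21,KYZ20} all require that field, or a completion of it, to be fixed in advance. It cannot be read off from the equation. What can be read off is the field that contains the \emph{coefficients} of the equation, and we show that this is enough.

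Throughout, $K$ is a finitely generated extension of $\Q$, for instance a number field or $\Q(t)$. Let $X$ be a smooth, geometrically connected, quasi-projective variety over $K$. A \emph{connection} on $X$ is a vector bundle on $X_{\bar K}$ with an integrable connection. We call it \emph{geometric} if it is a direct sum of irreducible connections each of which is, over some dense open set $U$, a subquotient of the Gauss--Manin connection of a smooth morphism $Y\to U$. By resolution of singularities and Deligne's semisimplicity theorem \cite[4.2.6]{De71}, it is equivalent to ask for a direct summand and a smooth projective morphism. Geometric connections have regular singularities.

A geometric connection has \emph{level} $N$ if the eigenvalues of its local monodromies, around the boundary of a normal crossings compactification, are $N$th roots of unity. Its \emph{degree} is the number of isomorphism classes among its conjugates under $\Gal(\bar K/K)$. A connection defined over an extension of $K$ of degree $d$ has degree at most~$d$.

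\begin{theorem}
\label{main}
For all $r$, $N$ and $d$ there are only finitely many isomorphism classes of geometric connections on $X$ of rank $r$, level $N$ and degree at most $d$.
\end{theorem}

\begin{proof}
By Proposition~\ref{reduce} we may assume that $X$ is a projective curve and that the connections are irreducible. By Cassels' embedding theorem \cite{Ca76} there is an embedding of $K$ in some $\Q_p$ for which $X$ has good reduction. Let $k$ be the compositum of all extensions of $\Q_p$ of degree at most $d$, which is a finite extension. Every class of degree at most $d$ is fixed by $\Gal(\bar k/k)$, so Theorem~\ref{local} applies.
\end{proof}

For differential operators this takes the following form. Apparent singularities are allowed, and are counted among the points of $S$.

\begin{corollary}
\label{operators}
Fix $r$ and $d$, a finite set $S\subset\PP^1(K)$ containing $\infty$, and $r$ exponents at each point of $S$. Only finitely many irreducible monic Fuchsian operators of order $r$, non-singular outside $S$ and with these exponents, are geometric and have coefficients in $K'(x)$ for some field $K'$ with $[K':K]\le d$.
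\end{corollary}

In particular, only finitely many trace fields occur. Thus real multiplication by fields of unbounded degree, as in \cite{HSZ23}, can only be reached by moving the singularities, changing the exponents or enlarging the field of definition.

In rank one, Theorem~\ref{main} says that a Jacobian has finitely many torsion points of bounded degree. The usual proof reduces these points modulo $p$, and handles $p$-power torsion with the group law. The analogue of $p$-power torsion in higher rank is a connection with bad reduction at~$p$. No prime is known to be good for all the connections at once, and there is no group law. What replaces it is Theorem~\ref{lattice}. It says that the graded Higgs bundle of the connection has a semistable integral model within a \emph{bounded} distance of the \'etale lattice. There are finitely many such models modulo $p^n$. This forces congruences between monodromy representations, and a theorem of Litt turns the congruences into finiteness.

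Geometric origin is a hypothesis here. We do not prove that equations with integral power series solutions are geometric, which is the conjecture of Bombieri and Dwork. Subject to that conjecture, Corollary~\ref{operators} applies to all irreducible equations with such solutions.

Section~\ref{remove} gets rid of the singularities, and Section~\ref{padic} attaches a $p$-adic representation to a connection. The lattices are compared in Section~\ref{calc}, and the proofs are completed in Section~\ref{congr}. Section~\ref{around} discusses earlier work, and Section~\ref{final} what remains open.

\begin{remark}[the hypotheses are needed]
Without the bound on the degree, the line minus any four points carries infinitely many geometric connections of rank two and level two \cite{LL23,YZ23}. Without the bound on the level there are Legendre's equations. Without semisimplicity there are the equations for $\log x+a\log(1-x)$ with $a\in\Q$.
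\end{remark}

\section{Removing the singularities}
\label{remove}

Call a set of isomorphism classes of geometric connections \emph{bounded} if their ranks and degrees are bounded and they have a common level. This is not affected by a finite extension of $K$. The irreducible constituents of an infinite bounded set form an infinite bounded set. We pass freely between connections and monodromy representations, using an embedding $\bar K\to\mathbb C$.

\begin{prop}
\label{reduce}
If some variety carries an infinite bounded set, then some smooth projective curve over a finitely generated field carries an infinite bounded set of irreducible connections.
\end{prop}

\begin{proof}
\emph{Step 1: a curve.} Embed a normal crossings compactification of $X$ in projective space and cut it with the generic linear subspace of codimension $\dim X-1$. This gives a curve in $X$ over a purely transcendental extension of $K$. It is transversal to the boundary, and it meets every dense open set defined over $\bar K$. Its fundamental group surjects onto that of $X$, by the Zariski--Lefschetz theorem. So restriction to this curve is injective on isomorphism classes and preserves boundedness.

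\emph{Step 2: the line.} After removing points from the curve $X$ and enlarging $K$, there is a finite \'etale map $\varphi\colon X\to\PP^1\setminus S$ with $S\subset\mathbb A^1(K)$ and $|S|\ge2$. Every $M$ is a direct summand of $\varphi^*\varphi_*M$. Hence the constituents of the connections $\varphi_*M$ form an infinite bounded set. Passing to a subset, we have an infinite bounded set of irreducible connections on $\mathbb A^1\setminus S$ with the same local Jordan forms, and with semisimple monodromy at $\infty$.

\emph{Step 3: no logarithms.} Let $\nu$ be the sum of $l-1$ over all Jordan blocks $J(\alpha,l)$ of the local monodromies. If $\nu>0$, we shall produce another set as at the end of Step~2 with a smaller $\nu$.

Suppose there is a block of size $l\ge2$ at $s_0\in S$; in particular the rank is at least two. Take another point $s_1\in S$ and twist by $(x-s_0)^a(x-s_1)^b$. Here $a,b\in\Q$ are chosen so that this block becomes unipotent and $1$ is not an eigenvalue at $\infty$. Next choose $\lambda=e^{2\pi i\mu}$ whose order is a prime that does not divide the order of any local eigenvalue.

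Katz's middle convolution $\MC_\lambda(M)$ is the connection on $\mathbb A^1\setminus S$ whose fibre at $y$ is the parabolic cohomology of $M\otimes(y-x)^\mu$. It is irreducible of rank at most $|S|\operatorname{rk}M$, and $\MC_{\lambda^{-1}}$ recovers $M$ from it. With our choices the local monodromy changes as follows.
\begin{itemize}
\item At a point of $S$, a block $J(\alpha,l)$ with $\alpha\ne1$ becomes $J(\alpha\lambda,l)$, and a block $J(1,l)$ becomes $J(\lambda,l-1)$. All other blocks are $J(1,1)$.
\item At $\infty$ the monodromy remains semisimple. Its eigenvalues are $\lambda^{-1}$ and $\lambda^{-1}$ times the old eigenvalues.
\end{itemize}
See \cite[Chapters 2, 3 and 6]{Ka96}, and \cite{DR07} for the version with connections. So $\nu$ decreases, and there is still a common level. The construction is algebraic and defined over $K$, so the degree does not increase. Finally $\MC_\lambda(M)$ is geometric. Indeed, if $M$ occurs in the cohomology of $f\colon Y\to U$ and $\lambda$ has order $q$, then $\MC_\lambda(M)$ occurs in the cohomology of the family $z^q=y-f\ne0$ over the $y$-line.

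\emph{Step 4: no singularities.} We may now assume that all local monodromies have finite order dividing some $N$. Pull back to the smooth projective curve obtained by adjoining the $N$th roots of $x-s$ for all $s\in S$. The pullbacks extend to the whole curve. Each $M$ is a direct summand of the pushforward of its pullback, so the constituents of the pullbacks form an infinite bounded set.
\end{proof}

\section{From a connection to a $p$-adic local system}
\label{padic}

It remains to prove the following local statement.

\begin{theorem}
\label{local}
Let $X$ be a smooth projective curve over $K$ and let $k$ be a finite extension of $\Q_p$. Fix an embedding $\bar K\to\bar k$ that maps $K$ into $k$, and suppose that $X_k$ has good reduction. Then there are only finitely many isomorphism classes of irreducible geometric connections of rank $r$ on $X$ that are fixed by $\Gal(\bar k/k)$.
\end{theorem}

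We may enlarge $k$ so that $X(k)\ne\emptyset$. We rename this field $k_0$, so that our classes are fixed by $\Gal(\bar k/k_0)$, and from now on $k$ denotes an extension of $k_0$ of degree~$r$. Let $O$ be its ring of integers, $\varpi$ a uniformizer, $C$ the completion of $\bar k$, and $\cX$ a smooth projective model of $X_k$ over $O$. We fix a generator $t$ of $\Z_p(1)$ in $B_\dR^+$ and write $\chi$ for the cyclotomic character.

\subsection{What we need from $p$-adic Hodge theory}
\label{facts}

We use three facts.

(a) To a de Rham local system $\HH$ on a smooth variety over a $p$-adic field one attaches, functorially, an algebraic connection $D(\HH)$ of the same rank with a Griffiths transverse filtration. This is compatible with tensor products and with restriction to open sets. For a smooth projective morphism $f$, the local system $R^if_*\Q_p$ is de Rham and yields the Gauss--Manin connection \cite[Theorem~1.1 and \S4.1]{DLLZ23}. A subobject of a de Rham local system is de Rham. So is a local system on a connected variety that is de Rham on a non-empty open set \cite[Theorem~3.9]{LZ17}.

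(b) Let $\HH$ be a de Rham $\Z_p$-local system on $X_k$ and put $D=D(\HH)$. Let $A$ be the endomorphism algebra of $\HH\otimes\Q_p$ on $X_{\bar k}$. Let $A_\dR$ be the algebra of horizontal endomorphisms of $D$, with its induced filtration. The comparison theorem in degree zero \cite[Theorem~8.4]{Sc13} gives a Galois equivariant isomorphism of filtered algebras
\begin{equation}
A\otimes_{\Q_p}B_\dR\cong A_\dR\otimes_kB_\dR,
\quad\text{and hence}\quad
A\otimes_{\Q_p}C\cong(\gr A_\dR)\otimes_kC.
\label{compA}
\end{equation}
We write $\bar e\in A\otimes C$ for the image of an element $e\in\Fil^0A_\dR$.

(c) On the pro-\'etale site of $X_k$ there are the completed structure sheaves $\hO^+\subset\hO$, and the sheaf $\OC=\gr^0\cO\mathbb B_\dR$ with its Higgs field \cite[\S6]{Sc13}, \cite[\S2]{LZ17}. Let $E=\bigoplus_jE^j$ be a graded Higgs bundle, with Higgs field $\theta\colon E^j\to E^{j-1}\otimes\Omega^1$. We write $\cV(E)$ for the kernel of the total Higgs field on $\bigoplus_jE^j\otimes\OC(-j)$. Taking $\gr^0$ of the isomorphism $\HH\otimes\cO\mathbb B_\dR\cong D\otimes\cO\mathbb B_\dR$ gives
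\begin{equation}
\HH\otimes\hO\cong\cV(\gr D).
\label{HT}
\end{equation}
Under this isomorphism $\bar e$ acts as $\gr e$.

The sheaf $\cV(E)$ is easy to write down. Let $T$ be an \'etale map from an affinoid in $X_k$ to the unit circle, and write $\theta=\theta_T\,\d\log T$. After adjoining all $p$-power roots of $1$ and of $T$ we have $\OC=\hO[Y]$, where $Y=t^{-1}\log(T/[T^\flat])$ \cite[Corollary~6.15]{Sc13}. We trivialize the Tate twists by $t$. The total Higgs field is then a multiple of $\theta_T+\partial/\partial Y$, so
\begin{equation}
\cV(E)=\exp(-Y\theta_T)(E\otimes\hO).
\label{frame}
\end{equation}
A Galois element $g$ sends $Y$ to $\chi(g)^{-1}(Y-\xi(g))$, where $\xi(g)\in\Z_p$ is the Kummer cocycle of $T$. In the frame \eqref{frame} it therefore acts by
\begin{equation}
g\cdot(v\otimes a)=\chi(g)^{-j}\exp\big(\xi(g)\theta_T\big)(v)\otimes g(a)
\quad\text{for } v\in E^j.
\label{action}
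\end{equation}
Over $X_C$ the grading plays no role, and \eqref{frame} defines $\cV(E)$ for every nilpotent Higgs bundle. This is compatible with quotients and exterior powers.

\subsection{Cutting out the connection}

A geometric connection need not be cut out of its Gauss--Manin connection by a known algebraic cycle. So we cannot match its de Rham and \'etale factors in advance. The next proposition avoids having to do so.

\begin{prop}
\label{cut}
For each connection $M$ in Theorem~\ref{local} there are a $\Z_p$-local system $\HH$ on $X$, defined over $K$ and de Rham over $k$, and an idempotent $e\in\Fil^0A_\dR$, with the following properties.
\begin{enumerate}
\item[(i)] The connection $eD$ on $X_k$ becomes isomorphic to $M$ over $\bar k$.
\item[(ii)] The image $V$ of $\bar e$ on a geometric stalk of $\HH\otimes C$ is an irreducible representation of $\pi_1(X_{\bar K})$.
\item[(iii)] Non-isomorphic connections give non-isomorphic representations $V$.
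\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $M$ occurs in the cohomology $H^i$ of a smooth projective family over $U\subset X_{\bar K}$. Shrink $U$ so that it is defined over $K$. The family is defined over a finite extension of $K$, and we view it as a family $f\colon Y\to U$ over $K$. The local system $R^if_*\Q_p$ is geometrically semisimple. Its largest geometric subobject that is unramified at the points of $X\setminus U$ is stable under the arithmetic fundamental group, and so extends to a local system on $X$. Let $\HH$ be a lattice in this extension. It is de Rham over $k_0$ by (a).

The restriction of $D$ to $U$ is a subconnection of the Gauss--Manin connection, and it extends to $X$. So it lies in the largest subconnection that extends to $X$. The latter also has the rank of $\HH$, by the complex Riemann--Hilbert correspondence and the comparison of Betti and \'etale cohomology. Hence the two are equal. It follows that $D$ is semisimple and that $M$ is a constituent of $D_{\bar k}$, of some multiplicity $n$.

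We work over $k_0$ for the moment. The algebras $A\otimes\bar k$ and $A_\dR\otimes\bar k$ are split semisimple, and $B_\dR^+$ contains $\bar k$. So \eqref{compA} identifies their central idempotents, and these lie in $\Fil^0$. Let $\varepsilon$ be the central idempotent that belongs to $M$. It is fixed by $\Gal(\bar k/k_0)$, so $B=\varepsilon A_\dR$ is a filtered $k_0$-algebra of dimension $n^2$. By \eqref{compA}, $(\gr B)\otimes C\cong\varepsilon(A\otimes C)$ is a matrix algebra. Hence $\gr B$ is central simple, say of index $s$.

The algebra $\gr B$ acts on the fibre of $\gr(\varepsilon D)$ at a point of $X(k_0)$. This fibre has dimension $nr$, while the dimension of every $(\gr B)$-module is divisible by $ns$. So $s$ divides $r$, and local class field theory shows that $\gr B$ splits over $k$. A grading of a matrix algebra comes from a cocharacter of $\mathrm{PGL}_n$, which can be diagonalized. Hence $\gr^0B\otimes k$ contains an idempotent of rank one. Since $\Fil^1B$ is a nilpotent ideal of $\Fil^0B$, it lifts to an idempotent $e\in\Fil^0B\otimes k$. Then $eD$ has rank $r$, which gives (i). Also $\bar e$ has rank one in $\varepsilon(A\otimes C)$, which gives (ii).

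For (iii), take two sets of data $(\HH_1,e_1)$ and $(\HH_2,e_2)$ and regard both idempotents as endomorphisms of $D(\HH_1\oplus\HH_2)$. If $V_1\cong V_2$, then $\bar e_1$ and $\bar e_2$ lie in the same simple factor $\varepsilon(A\otimes C)$. Then $\varepsilon e_1$ and $\varepsilon e_2$ are both non-zero, so $M_1$ and $M_2$ are both the constituent that belongs to $\varepsilon$.
\end{proof}

We fix such data for each $M$ and put
\[
E=\gr(eD),\qquad \Lambda=(\HH\otimes\hO^+)\cap\bar e(\HH\otimes\hO).
\]
Both are defined over $k$. By \eqref{HT}, $\Lambda$ is a lattice in $\cV(E)$. Over $X_C$ it equals $V^\circ\otimes_{O_C}\hO^+$, where $V^\circ$ is the intersection of $V$ with the stalk of $\HH\otimes O_C$. This is a free $O_C$-module of rank $r$, and $\pi_1(X_C)$ acts on each $V^\circ/p^n$ through a finite quotient.

The indices $j$ with $E^j\ne0$ are consecutive. Otherwise Griffiths transversality would make a step of the filtration into a proper subconnection. So any two of them differ by less than $r$.

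\section{Lattice calculation}
\label{calc}

Cover $\cX$ by finitely many affine open sets $\cU_a$, each meeting the special fibre and having an \'etale map $T_a\colon\cU_a\to\mathbb G_m$. We write $Y_a$ and $\theta_a$ for the corresponding objects in \eqref{frame}. Over $X_C$, the element
\[
\beta_{ab}=Y_a-\frac{\d\log T_a}{\d\log T_b}\,Y_b
\]
is killed by the Higgs field, so it is a section of $\hO$ on the fibre product of the two towers. We include the case $a=b$, which compares two choices of roots. We have $Y_a\theta_a=Y_b\theta_b+\beta_{ab}\theta_a$. By quasi-compactness there is an integer $m$ such that $\varpi^m$ and all the $\varpi^m\beta_{ab}$ lie in $p^2\hO^+$. We fix $m$, which does not depend on $M$.

A \emph{model} of a nilpotent Higgs bundle $(E,\theta)$ on $X_k$ is a vector bundle $\cE$ on $\cX$ with generic fibre $E$, such that $\varpi^{-m}\theta$ maps $\cE$ to $\cE\otimes\Omega^1_{\cX/O}$. We write $\bar\cE$ for its special fibre, with the Higgs field induced by $\varpi^{-m}\theta$. The model is \emph{semistable} if $\bar\cE$ is a semistable Higgs bundle. A model defines a lattice
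\[
\cW(\cE)=\exp(-Y_a\theta_a)(\cE\otimes\hO^+)\subset\cV(E)
\]
on $X_C$. Indeed, the transition matrices $\exp(-\beta_{ab}\theta_a)$ are polynomials in $\varpi^{-m}\theta_a$ with constant term $1$ and all other coefficients in $p\hO^+$. This has two consequences:
\begin{enumerate}
\item[(W1)] $\cW(\cE)/p^n$ depends only on the pair $(\cE,\varpi^{-m}\theta)$ modulo $p^n$;
\item[(W2)] $\cW(\cE)/p$ is canonically $\cE\otimes\hO^+/p$.
\end{enumerate}

Two lattices are \emph{$c$-close} if $\varpi^c$ times either one is contained in the other. In this section, `bounded' means bounded in terms of $r$, $\cX$ and the charts only.

\begin{theorem}
\label{lattice}
There is a bounded constant $c$ with the following property. For each connection $M$ in Theorem~\ref{local}, the Higgs bundle $E$ has a semistable model $\cE$ over $O$ such that $\cW(\cE)$ and $\Lambda$ are $c$-close.
\end{theorem}

We first work at a single point, and then spread the result over the curve.

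\subsection{At the Gauss point}

Let $F$ be the fraction field of the completed local ring of $\cX$ at the generic point of the special fibre. It is discretely valued with uniformizer $\varpi$. Let $O_F$ be its valuation ring, $G$ its absolute Galois group, $\bF$ its completed algebraic closure, and $\bR$ the valuation ring of $\bF$. This gives a geometric point $\eta$ of $X_C$ above the Gauss point.

Put $T=T_1$ and choose $p$-power roots of $T$ in $\bF$. By \eqref{frame}, the fibre of $\cV(E)$ at $\eta$ is $E_F\otimes_F\bF$, and $G$ acts on it by \eqref{action}. The fibre $\Lambda_\eta=V^\circ\otimes\bR$ is a lattice in it. This lattice is stable under $G$, because $\Lambda$ is defined over $k$.

Vector bundles on the regular surface $\cX$ are determined in codimension one. So a model $\cE$ of $E$ is the same thing as an $O_F$-lattice $\cE_\eta\subset E_F$ that is stable under $\varpi^{-m}\theta_T$. The fibre of $\cW(\cE)$ at $\eta$ is $\cE_\eta\otimes\bR$.

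\begin{lemma}
\label{descent}
There are a bounded constant $c_1$ and an $O_F$-lattice $L\subset E_F$, stable under $\varpi^{-m}\theta_T$, such that $L\otimes\bR$ and $\Lambda_\eta$ are $c_1$-close.
\end{lemma}

\begin{proof}
We use two estimates for an element $a\in\bF$. The first is Ax's theorem \cite{Ax70}:
\begin{equation}
\inf_{b\in F}|a-b|\le|p|^{-2}\sup_{g\in G}|g(a)-a|.
\label{Ax}
\end{equation}
For the second, let $P\subset G$ be the subgroup that fixes the chosen roots of $T$, so that $\xi$ vanishes on $P$. The reduction of $T$ is a $p$-basis of the residue field of $F$. Hence the fixed field of $P$ is discretely valued with perfect residue field. By Tate's theorem \cite[\S3.3]{Ta67}, $H^0(P,\bF(n))=H^1(P,\bF(n))=0$ for $n\ne0$. So the coboundary map is a continuous bijection from $\bF(n)$ onto the Banach space of continuous cocycles. The open mapping theorem gives a bounded constant $B$ with
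\begin{equation}
|a|\le B\sup_{g\in P}|\chi(g)^ng(a)-a|\quad\text{for } 0<|n|<r.
\label{Tate}
\end{equation}

\emph{Step 1: the graded pieces.} The subspaces $E^{\le j}_F\otimes\bF$ are stable under $G$. Let $\Lambda^j$ be the image of $\Lambda_\eta\cap(E_F^{\le j}\otimes\bF)$ in $E^j_F\otimes\bF$. It is a free $\bR$-lattice, since $\bR$ is a valuation ring. It is stable under the untwisted action $1\otimes g$, since $\chi(g)$ is a unit. We claim that $\Lambda^j$ is within a bounded distance of $L^j\otimes\bR$ for some $O_F$-lattice $L^j$.

Take a basis $v_1,v_2,\dots$ of $E^j_F$. Suppose inductively that the part of $\Lambda^j$ in the $\bF$-span of $v_1,\dots,v_{i-1}$ is within a bounded distance of their $\bR$-span. Rescale $v_i$ by a power of $\varpi$ so that $\Lambda^j$ contains an element $w=v_i+\sum_{l<i}a_lv_l$, but contains no such element with $\varpi^{-1}v_i$ in place of $v_i$. Then $(1\otimes g)w-w\in\Lambda^j$, so the differences $g(a_l)-a_l$ are bounded. By \eqref{Ax} there are $b_l\in F$ with $a_l-b_l$ bounded. Replacing $v_i$ by $v_i+\sum b_lv_l$ completes the induction.

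\emph{Step 2: the splitting.} Put $L=\bigoplus L^j$. We claim that $\Lambda_\eta$ is within a bounded distance of $L\otimes\bR$. Suppose this is known for the parts in $E^{<j}_F\otimes\bF$. Let $v$ be an element of $L^j$, multiplied by a bounded power of $\varpi$ so that $v\in\Lambda^j$. Lift it to $v+w\in\Lambda_\eta$ with $w\in E^{<j}_F\otimes\bF$. For $g\in P$, formula \eqref{action} gives
\[
\chi(g)^jg\cdot(v+w)-(v+w)=\chi(g)^jg\cdot w-w\in\Lambda_\eta\cap(E^{<j}_F\otimes\bF).
\]
If $a$ is a coordinate of $w$ in a basis of $L^i$ with $i<j$, it follows that $\chi(g)^{j-i}g(a)-a$ is bounded. By \eqref{Tate}, $a$ is bounded. So a bounded multiple of $v$ lies in $\Lambda_\eta$. The opposite inclusion follows, because $\Lambda_\eta$ and $L\otimes\bR$ have graded pieces within a bounded distance of each other.

\emph{Step 3: the Higgs field.} Since $T$ is not a $p$th power in $F$, some $g\in G$ has $\xi(g)\in\Z_p^\times$. This element preserves $\Lambda_\eta$. By \eqref{action} and Step~2, $\exp(\xi(g)\theta_T)$ maps $L$ into a bounded multiple of $L$. Its component of degree $-1$ is $\xi(g)\theta_T$, so $\theta_T(L^j)\subset\varpi^{-b}L^{j-1}$ with $b\ge0$ bounded. Finally replace $L^j$ by $\varpi^{(j-j_0)(b+m)}L^j$, where $j_0$ is the least index. This moves $L$ by a bounded amount and makes it stable under $\varpi^{-m}\theta_T$.
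\end{proof}

\subsection{From the Gauss point to the curve}

In the next lemma, a \emph{flat lattice} is a sheaf $\bigwedge^sV^\circ\otimes\hO^+$ on $X_C$, and $\cE$ is a model of any nilpotent Higgs bundle.

\begin{lemma}
\label{spread}
\textup{(i)} Let each of $\Lambda_1,\Lambda_2$ be a flat lattice or of the form $\cW(\cE)$. If a morphism $\Lambda_1[1/p]\to\Lambda_2[1/p]$ maps $\Lambda_{1,\eta}$ into $\Lambda_{2,\eta}$, then it maps $\Lambda_1$ into $\Lambda_2$.

\textup{(ii)} Let $\phi$ be a morphism from a flat lattice to $\cW(\cE)$, and let $\bar\cL\subset\bar\cE$ be a line subbundle. Suppose that for some $w\in\bigwedge^sV^\circ$ the reduction of $\phi(w)$ at $\eta$ is non-zero and lies in $\bar\cL$. Then $\deg\bar\cL\ge0$.
\end{lemma}

\begin{proof}
Take an affine open set inside some $\cU_a$, meeting the special fibre, on which the models involved are trivial. Let $U\subset X_C$ be the corresponding affinoid and $\tilde U$ its universal pro-finite \'etale cover. All our lattices are free on $\tilde U$. The ring $\hO^+(\tilde U)$ is the $p$-adic completion of the integral closure of $\cO^+(U)$ in this cover \cite[Lemma~4.10]{Sc13}.

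A function on a finite \'etale cover of $U$ is integral over $\cO^+(U)$ as soon as it has absolute value at most $1$ at every point above the Gauss point. Indeed, the coefficients of its characteristic polynomial then have Gauss norm at most $1$. By approximation the same criterion describes $\hO^+(\tilde U)$ inside $\hO(\tilde U)$. Every point of $\tilde U$ above the Gauss point comes from a lift of $\eta$. This proves (i).

For (ii), lift $\eta$ to $\tilde U$ and extend $w$ to a flat section on $\tilde U$. By (W2), the reduction $\bar w$ of $\phi(w)$ at $\eta$ is a section of $\bar\cE$ over an algebraic closure of the function field of the special fibre, and it does not depend on the chart. Its coordinates are reductions of elements of $\hO^+(\tilde U)$, so they are integral over the coordinate ring of the reduction of $U$. This holds for every $U$. Hence $\bar w$ is a non-zero regular section of the pullback of $\bar\cL$ to some normal projective curve that is finite over the special fibre. Therefore $\deg\bar\cL\ge0$.
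\end{proof}

\subsection{The nearest semistable model}

\begin{proof}[Proof of Theorem~\ref{lattice}]
The bundle $E$ has degree zero, because $eD$ carries a connection. We check that it is a semistable Higgs bundle. Let $Q$ be a quotient Higgs bundle of rank $s$. The Higgs field of $\det Q$ is nilpotent, hence zero. So we get a surjection $\bigwedge^sV\otimes\hO\to\det Q\otimes\hO$. Choose a model of $\det Q$. Since $C$ and $\bF$ have the same value group, we can scale the surjection by a constant in $C$ so that it maps one lattice onto the other at $\eta$. Both parts of Lemma~\ref{spread} then apply and give $\deg Q\ge0$.

By Langton's theorem for Higgs bundles over a discrete valuation ring \cite[Theorem~5.1]{La14}, $E$ has a semistable model. Let $L$ and $c_1$ be as in Lemma~\ref{descent}. Among the semistable models with $\cE_\eta\supset L$, choose one for which $\cE_\eta/L$ has the least length. There are a basis $v_1,\dots,v_r$ of $\cE_\eta$ and integers $0\le a_1\le\dots\le a_r$ such that the vectors $\varpi^{a_i}v_i$ form a basis of $L$. We have $a_1=0$, as otherwise $\varpi\cE$ would be a better choice. We claim that
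\begin{equation}
a_{s+1}-a_s\le2rc_1\quad\text{for } 1\le s<r.
\label{gap}
\end{equation}

Suppose that $\delta=a_{s+1}-a_s>2rc_1$. Let $\bar\cF\subset\bar\cE$ be the subbundle that is generically spanned by $v_1,\dots,v_s$. Since $L$ is stable under $\varpi^{-m}\theta_T$, the coefficient of $v_l$ in $\varpi^{-m}\theta_T(v_i)$ is divisible by $\varpi^{a_l-a_i}$ for $i\le s<l$. So $\bar\cF$ is a Higgs subbundle.

Put $a=a_1+\dots+a_s$, and measure vectors in $\bigwedge^s\Lambda_\eta$ by their coordinates in the basis $v_{i_1}\wedge\dots\wedge v_{i_s}$. This lattice is $sc_1$-close to $\bigwedge^sL\otimes\bR$, which has two consequences. First, it contains $\varpi^{a+sc_1}v_1\wedge\dots\wedge v_s$. Second, all coordinates of its elements, other than the one at $v_1\wedge\dots\wedge v_s$, have absolute value at most
\[
|\varpi|^{a+\delta-sc_1}<|\varpi|^{a+sc_1}.
\]
Choose $w\in\bigwedge^sV^\circ$ of the largest norm, and $\alpha\in C$ with $|\alpha|$ equal to this norm. Then $\alpha^{-1}\bigwedge^s\Lambda\subset\cW(\bigwedge^s\cE)$ by Lemma~\ref{spread}(i). The reduction of $\alpha^{-1}w$ at $\eta$ is a non-zero multiple of $v_1\wedge\dots\wedge v_s$. So Lemma~\ref{spread}(ii) gives $\deg\bar\cF\ge0$, and semistability gives $\deg\bar\cF=0$.

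Now let $\cE'$ be the kernel of $\cE\to\bar\cE/\bar\cF$. It is a model. Its special fibre is an extension of $\bar\cF$ by $\bar\cE/\bar\cF$, which are semistable Higgs bundles of degree zero, so $\cE'$ is semistable. The lattice $\cE'_\eta$ has the basis $v_1,\dots,v_s,\varpi v_{s+1},\dots,\varpi v_r$, so it contains $L$ and is smaller than $\cE_\eta$. This contradicts the choice of $\cE$ and proves \eqref{gap}.

It follows that $a_r\le2r^2c_1$. Hence $\cE_\eta\otimes\bR$ and $\Lambda_\eta$ are $c$-close with $c=(2r^2+1)c_1$. By Lemma~\ref{spread}(i), so are $\cW(\cE)$ and $\Lambda$.
\end{proof}

\section{Congruences between characters}
\label{congr}

\begin{prop}
\label{classes}
For each $n$, the characters of the representations $V$ attached to the connections in Theorem~\ref{local} fall into finitely many classes modulo $p^n$.
\end{prop}

\begin{proof}
Let $g$ be the genus of $X$. In a semistable Higgs bundle, consecutive Harder--Narasimhan slopes of the underlying bundle differ by at most $\max(2g-2,0)$. So the semistable Higgs bundles of rank $r$ and degree zero on the special fibre form a bounded family. The residue field is finite, so there are finitely many of them. A bundle modulo $\varpi^i$ has finitely many lifts modulo $\varpi^{i+1}$, and each of these has finitely many Higgs fields. Hence the models of Theorem~\ref{lattice} fall into finitely many isomorphism classes modulo $p^{n'}$, where we take $n'=n+4c+1$.

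Suppose that the models of $M_1$ and $M_2$ are isomorphic modulo $p^{n'}$. By (W1), $\cW(\cE_1)/p^{n'}\cong\cW(\cE_2)/p^{n'}$. Multiplication by $\varpi^c$ maps $\Lambda_i$ to $\cW(\cE_i)$ and $\cW(\cE_i)$ to $\Lambda_i$. Composing these maps, we get
\[
\Phi\colon\Lambda_1/p^{n'}\to\Lambda_2/p^{n'},\qquad
\Psi\colon\Lambda_2/p^{n'}\to\Lambda_1/p^{n'},\qquad
\Phi\Psi=\Psi\Phi=\varpi^{4c}.
\]
Let $Z\to X_C$ be a connected finite \'etale Galois cover that trivializes both $V_i^\circ/p^{n'}$. On $Z$, the maps $\Phi$ and $\Psi$ are matrices over the ring $H^0(Z,\hO^+/p^{n'})$. The constants $O_C/p^{n'}$ inject into this ring. By Scholze's primitive comparison theorem \cite[Theorem~5.1]{Sc13} and induction on $n'$, the cokernel is killed by the maximal ideal of $O_C$. So $\varpi\Phi$ is a constant matrix. As it is defined on $X_C$, it intertwines the actions $\rho_1,\rho_2$ of $\pi_1(X_C)$. For every $\gamma$ in this group we obtain, modulo $p^{n'}$,
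\[
\varpi^{4c+1}\tr\rho_1(\gamma)=\tr\big(\Psi\,\varpi\Phi\,\rho_1(\gamma)\big)
=\tr\big(\Psi\,\rho_2(\gamma)\,\varpi\Phi\big)=\varpi^{4c+1}\tr\rho_2(\gamma).
\]
Hence the two characters are congruent modulo $p^n$.
\end{proof}

A continuous representation of $\pi_1(X_{\bar K})$ over $C$ is called \emph{arithmetic} if it is a subquotient of the restriction of a continuous representation of $\pi_1(X_{K'})$, for some finite extension $K'/K$. Litt \cite[Theorem~1.1.3]{Li21} proved the following. Let $\bar\rho$ be a representation of $\pi_1(X_{\bar K})$ of dimension $r$ over a finite field of characteristic $p$, and let $0<\epsilon\le1$. Then only finitely many semisimple arithmetic representations of dimension $r$ over $C$ satisfy $\tr\rho\equiv\tr\bar\rho\bmod p^\epsilon$.

\begin{proof}[Proof of Theorem~\ref{local}]
By Proposition~\ref{cut}, the representations $V$ are irreducible and arithmetic, and they distinguish the connections. By Proposition~\ref{classes} and Newton's identities, they fall into finitely many classes within which all characteristic polynomials agree modulo $p$. Take one member of a class. As a constituent of $\HH\otimes\bar\Q_p$, it is defined over a finite extension of $\Q_p$, of some ramification index $e$. Let $\bar\rho$ be its reduction. Litt's theorem with $\epsilon=1/e$ shows that the class is finite.
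\end{proof}

\begin{proof}[Proof of Corollary~\ref{operators}]
If any such operator exists, the exponents are rational, so the level is fixed. By Theorem~\ref{main} the operators define finitely many connections on $\PP^1\setminus S$. Fix one of them, $M$.

An operator that defines $M$ is the annihilator of a section $v$ of $M$. The poles of $v$ along $S$, measured in Deligne's canonical extension, are bounded in terms of the exponents. So $v$ lies in a fixed finite-dimensional space $W$. The Wronskian
\[
v\mapsto v\wedge v'\wedge\dots\wedge v^{(r-1)}
\]
is a homogeneous polynomial map of degree $r$ from $W$ to the sections of $\det M$. It vanishes only at $v=0$, because $M$ is irreducible. So it induces a morphism on $\PP(W)$ with finite fibres. For our sections $v$ the Wronskian has no zeros outside $S$, and its orders at the points of $S$ are determined by the exponents. Hence it is determined up to a constant. This leaves finitely many lines in $W$, and each line determines the operator.
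\end{proof}

\section{Around the accessory parameter problem}
\label{around}

\subsection{Earlier finiteness theorems}

Deligne \cite{De87} proved that a complex variety carries finitely many $\Q$-local systems of given rank that underlie polarizable integral variations of Hodge structure. This covers geometric local systems whose trace field has bounded degree. Litt \cite{Li21} replaced $\Q$ by a fixed finite extension of $\Q_p$; his theorem on congruences is an essential input above. Krishnamoorthy, Yang and Zuo \cite{KYZ20} proved finiteness for geometrically irreducible log crystalline local systems with coefficients in a fixed ring $\Z_{p^f}$ and Hodge--Tate weights in a short interval.

In all three theorems the coefficients of the \emph{monodromy} are restricted. In Theorem~\ref{main} they are not, and a connection defined over $\Q$ may be a small factor of a Gauss--Manin connection of unknown size. In Theorem~\ref{local} the connection may moreover have arbitrarily bad reduction at $p$.

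In rank one, Theorem~\ref{local} is a consequence of Mattuck's theorem \cite{Ma55} on the points of abelian varieties over $p$-adic fields. The closest case in higher rank that we know concerns the line minus four points, with three unipotent local monodromies and one that is minus a unipotent. There the geometric connections of rank two have been classified in terms of torsion points on an elliptic curve \cite{LL23,YZ23,LSW22}, so finiteness again comes from a group law. These are the local monodromies of the equations in \cite{HSZ23}.

\subsection{Sources of the method}

The lattices $\cW(\cE)$ are those of Faltings' $p$-adic Simpson correspondence for small Higgs bundles \cite{Fa05}. Counting semistable bundles over finite rings in order to compare representations is an idea familiar from Deninger and Werner \cite{DW05} and from Higgs--de Rham flows \cite{LSZ19}. The elementary modification in the proof of Theorem~\ref{lattice} is Langton's. We do not need to know which Higgs bundles come from representations; see \cite{XZ26} for recent progress on that question. Theorem~\ref{lattice} starts from a representation, and the point is that its constant is the same for all of them.

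Step~3 of Proposition~\ref{reduce} is a general form of a device in \cite{HSZ23}, where dividing the coefficients of a series by $\binom{2n}n$ turns a second order equation with logarithms into one with algebraic solutions. The same middle convolution is central in \cite{LL23}.

\section{Conclusion and future work}
\label{final}

For given singularities and exponents, the Picard--Fuchs equations over a number field form a finite list. The lists are not yet computable, since Litt's theorem is not effective.

Two uniform versions suggest themselves. One could let the singular points move and ask for a finite list of monodromy groups. Already for four points this would contain the uniform boundedness of torsion on elliptic curves, and our constants depend on the reduction of the curve. One could also let the exponents vary, and ask whether the equations then fill out finitely many families, as the hypergeometric ones do.

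The harder part of Dwork's problem is untouched. For an equation such as \eqref{apery} with an integral solution, we have no $p$-adic local system to which Theorem~\ref{lattice} could be applied. Constructing one from integrality alone would be a large step towards the conjecture of Bombieri and Dwork, and towards Zagier's conjecture \cite{Za09} on Ap\'ery-like recurrences.

\end{document}
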